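\documentclass[10pt]{article}

\usepackage{amssymb,amsmath,amsfonts,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\Sin}{\Sigma_{\mathrm{in}}}
\newcommand{\Sout}{\Sigma_{\mathrm{out}}}

\numberwithin{equation}{section}

\begin{document}

\title{{\bf Blow-Up for Wave Maps of Non-Zero Degree \\ in Three Space Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Co-rotational wave maps from $\RR^{1+3}$ to $S^3$ are governed by the
energy-supercritical equation
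\[ \psi_{tt}-\psi_{rr}-\frac{2}{r}\,\psi_r+\frac{\sin 2\psi}{r^2}=0 . \]
We prove that every smooth solution of finite energy $\En$ and non-zero degree
blows up, and that its lifespan is at most $C\En$ with a universal constant $C$.
In the language of field theory, every spherically symmetric ``texture''
collapses. As an application, we show that a smooth solution with compactly
supported data either blows up before a time determined by its energy and its
support, or exists globally and scatters.
\end{abstract}

\section{Introduction}

The subject of this paper is the formation of singularities for the equation
\begin{equation}\label{eq-wm}
\psi_{tt}-\psi_{rr}-\frac{2}{r}\,\psi_r+\frac{\sin 2\psi}{r^2}=0, \qquad r>0 .
\end{equation}
A real-valued function $\psi(t,r)$ solves (\ref{eq-wm}) exactly if
\[
\Phi(t,x)=\Big(\frac{x}{|x|}\sin\psi(t,|x|),\ \cos\psi(t,|x|)\Big)
\]
is a {\em wave map} from Minkowski space $\RR^{1+3}$ to the sphere $S^3$. In
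physics, $\Phi$ is a spherically symmetric field of the $SU(2)$ sigma model. The
conserved energy is
\begin{equation}\label{def-En}
\En=\int_0^\infty\big(r^2\psi_t^2+r^2\psi_r^2+2\sin^2\psi\big)\diff r .
\end{equation}
If $\En$ is finite, then $\psi$ tends to a multiple of $\pi$ as $r\to\infty$. We
subtract this multiple, so that a smooth solution satisfies
\begin{equation}\label{eq-bc}
\psi(t,0)=k\pi, \qquad \psi(t,\infty)=0
\end{equation}
for some $k\in\ZZ$. Up to a sign, $k$ is the {\em degree} of $\Phi(t,\cdot)$.

Fields with $k\neq0$ are known in cosmology as {\em textures} \cite{Turok}. A
texture cannot disperse without losing its degree. Nor can it be static, because
shrinking it lowers its energy \cite{Derrick}. Textures are therefore expected to
collapse; see \cite{TS,BCT,LHI} for exact solutions and simulations. These
considerations do not exclude, however, that a texture oscillates or shrinks for
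all time while it remains smooth. We show that this never happens. If $T_+$ denotes
the lifespan of a smooth solution of finite energy, then
\begin{equation}\label{eq-result}
k\neq0 \quad\Longrightarrow\quad T_+\leq C\En ,
\end{equation}
where $C$ is a universal constant. Nothing is assumed about the size, the shape or
the initial velocity of the texture. The precise statement is
Theorem~\ref{th-blowup}.

Let us recall what is known about (\ref{eq-wm}). Shatah \cite{Shatah} found a
self-similar blow-up solution, whose closed form $2\arctan(r/(T-t))$ is due to
Turok and Spergel \cite{TS}. Bizo\'n \cite{Bizon} constructed infinitely many
further ones. The stability of Shatah's solution was proved in
\cite{Donninger,CDX} and refined in \cite{Glogic,DW}. These theorems give blow-up
for data close to a special solution. For arbitrary large data, the closest result
we know is that of Dodson and Lawrie \cite{DL}: a solution whose scale-invariant
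Sobolev norm stays bounded is global and scatters. This leaves open whether a
solution that does not scatter has to break down in finite time. The corresponding
question was recently answered for radial solutions of the Zakharov system
\cite{Liu} and of the mass-critical fractional Schr\"odinger equation \cite{ND},
under the assumption of negative energy. The energy (\ref{def-En}) is positive,
and we are not aware of an earlier blow-up criterion for (\ref{eq-wm}) that is
not perturbative.

Our estimates also give information when $k=0$. For compactly supported data, we
prove in Theorem~\ref{th-scatter} that a solution which survives long enough is
global and scatters. No a priori bound is assumed. Thus the two outcomes seen in
the simulations of \cite{BCT,LHI}, {\em dispersion} and {\em collapse in finite
time}, are the only possible ones.

One step of the proof resembles the work of Fr\"ohlich and Lenzmann \cite{FL} on
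boson stars. They regard their equation as a linear one, with velocities bounded
by one, in a self-generated potential. By spherical symmetry, this potential is
bounded by a multiple of $1/|x|$, however concentrated the solution may be. That
bound suffices to control a virial identity with the weight $|x|^2$. We find the
same structure in (\ref{eq-wm}). For a suitable function $m$, the quantities
$V=r\psi_r+m(\psi)$ and $Z=r\psi_t$ solve the massless Dirac system
\begin{equation}\label{eq-dirac}
Z_t=V_r-\frac{\kappa}{r}\,V, \qquad V_t=Z_r+\frac{\kappa}{r}\,Z ,
\end{equation}
where $\kappa=\kappa(\psi)$ satisfies $|\kappa|\leq1$. Because of this bound, the
virial identity with the weight $r^2$ has a sign for every solution. Formally,
\begin{equation}\label{eq-virial}
\frac{\dd}{\dd t}\int_0^\infty r^2VZ\diff r
=-\int_0^\infty r\big[(1+\kappa)V^2+(1-\kappa)Z^2\big]\diff r\leq0 .
\end{equation}
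Unlike in \cite{FL}, no nonnegative quantity is driven below zero here. We use a
local version of (\ref{eq-virial}) to show that the nonlinear core of a smooth
solution cannot carry a dipole field $c(t)/r^2$. On the other hand, if $T_+$ is
much larger than $\En$, then there is a time near which very little radiation
enters or leaves, on any scale. At such a time the outer field of a texture would
have to contain a dipole field, and we reach a contradiction.

Several other ingredients have precedents. The variable $V$ is modelled on
Bogomolny's factorization \cite{Bogomolny}, which was used for two-dimensional wave
maps in \cite{RS}. Excluding non-radiating solutions by means of a singular static
solution is the strategy of the channel of energy method \cite{DKM,KLS,DL}. Shen
\cite{Shen} used a maximal function of the radiation to select times for the
energy-critical wave equation. The commutation formula in Appendix~B is the one
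behind the Newman--Penrose constants \cite{NP}.

We do not determine the rate or the profile of the blow-up. In particular, we do
not prove the conjecture of \cite{BCT} that Shatah's profile is the generic one.
Maps without symmetry and higher dimensions are not treated either.

\subsubsection*{Notation}
Subscripts $t$ and $r$ denote partial derivatives. We write
\[ L=\partial_t+\partial_r, \qquad \Lb=\partial_t-\partial_r , \]
and we call the integral curves of $L$ and $\Lb$ {\em outgoing} and {\em incoming
rays}. The letter $C$ stands for universal constants, which may change from line
to line, and $O(a)$ is a quantity bounded by $Ca$.

\section{Main Results}

We consider the initial value problem
\begin{equation}\label{eq-ivp}
\left\{\begin{array}{l}
\displaystyle \psi_{tt}-\psi_{rr}-\frac{2}{r}\,\psi_r+\frac{\sin 2\psi}{r^2}=0,\\[2mm]
\psi(0,r)=\psi_0(r), \quad \psi_t(0,r)=\psi_1(r),
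\end{array}\right.
\end{equation}
for the following class of data.

\begin{assumption}\label{ass-1}
There is $k\in\ZZ$ such that $(\psi_0-k\pi)/r$ and $\psi_1/r$ extend to smooth even
functions on $\RR$. The energy $\En$ is finite, and $\psi_0(r)\to0$ as
$r\to\infty$.
\end{assumption}

Regarded as a radial function on $\RR^5$, $w=(\psi-k\pi)/r$ solves
\begin{equation}\label{eq-5d}
w_{tt}-\Delta w=w^3h(|x|w), \qquad h(y)=\frac{2y-\sin2y}{y^3},
\end{equation}
where $h$ is smooth, even and bounded. We use the standard local theory; see, for
example, \cite{SS}. It provides a unique smooth solution on a maximal interval
$[0,T_+)$, which conserves $\En$ and satisfies (\ref{eq-bc}). A smooth solution of
(\ref{eq-5d}) can be continued as long as it is bounded, and $w$ is bounded away
from $r=0$ by (\ref{ineq-point}) below. Hence the following alternative holds:
\begin{equation}\label{eq-alt}
\mbox{if $T_+<\infty$, then $w$ is unbounded on $[0,T_+)\times\{r\leq\varepsilon\}$
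for every $\varepsilon>0$.}
\end{equation}

\subsection{Blow-Up}

\begin{theorem}\label{th-blowup}
There is a universal constant $C_*$ with the following property. If the data
satisfy Assumption~\ref{ass-1} with $k\neq0$, then the solution of (\ref{eq-ivp})
has lifespan
\[ T_+\leq C_*\En . \]
In particular, $\limsup_{t\nearrow T_+}\sup_{r\leq1}|\psi_r(t,r)|=\infty$.
\end{theorem}

\begin{remarks*}
1) Replacing $\psi(t,r)$ by $\psi(t/\lambda,r/\lambda)$ multiplies both $T_+$ and
$\En$ by $\lambda$. So the linear dependence on $\En$ is optimal. By time reversal,
the same bound holds for negative times. We obtain $C_*$ by a compactness argument
and give no numerical value for it.

2) There is a local criterion, which also applies to data of degree zero. Suppose
that the energy of the data in $\{r\leq R\}$ is at most $cR$, for a small universal
constant $c$, and that $|\psi_0(R)-\psi_0(0)|\geq\pi/2$. Then $T_+\leq R/2$.
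Indeed, on $[R/2,R]$ we have $\psi_0=j\pi+O(\sqrt c)$ for some integer $j\neq k$.
Multiply $(\psi_0-j\pi,\psi_1)$ by a cutoff that equals one for $r\leq R/2$ and
zero for $r\geq R$. The new data have non-zero degree and energy $O(cR)$. The claim
follows from Theorem~\ref{th-blowup}, (\ref{eq-alt}) and the finite speed of
propagation.

3) Theorem~\ref{th-blowup} is a hyperbolic counterpart, in the co-rotational class,
of the theorem of Chen and Ding \cite{CD} on blow-up of the harmonic map heat flow
for homotopically nontrivial data of small energy.
\end{remarks*}

\subsection{A Dispersion Result}

Our second theorem concerns data of any degree that vanish for large $r$.

\begin{theorem}\label{th-scatter}
There is a universal constant $C_{**}$ with the following property. Let the data
satisfy Assumption~\ref{ass-1} and vanish for $r\geq R$, where $R>0$. Put
$T_1=C_{**}(\En+R)$. Then either $T_+\leq T_1$, or else $T_+=\infty$, $k=0$ and
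\begin{equation}\label{ineq-decay}
|\psi(t,r)|\leq C\,\frac{\sqrt{\En r}}{t+r} \qquad\mbox{for $t\geq T_1$.}
\end{equation}
In the second case there is a solution $w_+$ of the free wave equation on
$\RR^{1+5}$ such that
\begin{equation}\label{eq-scatter}
\lim_{t\to\infty}\|\nabla_{t,x}(w-w_+)(t)\|_{L^2(\RR^5)}=0 .
\end{equation}
\end{theorem}

\begin{remark*}
In contrast to \cite{DL}, no bound on a scale-invariant norm of the solution is
assumed. On the other hand, we need compact support, and we state scattering in the
energy norm only.
\end{remark*}

\section{Proof of Main Results}

\subsection{Proof of Theorem \ref{th-blowup}}

We divide the proof into four steps. The assumption $k\neq0$ is used only at the
very end.

\subsubsection*{Step 1: Preliminaries}

Since $\psi(t,\infty)=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{ineq-point}
r\,\psi(t,r)^2\leq\int_r^\infty s^2\psi_r(t,s)^2\diff s\leq\En .
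\end{equation}
The function $U=r\psi$ is smooth up to $r=0$ and satisfies
\begin{equation}\label{eq-U}
U_{tt}-U_{rr}=-\frac{\sin2\psi}{r}, \qquad U(t,0)=0 .
\end{equation}
We have $U_r^2=r^2\psi_r^2+(r\psi^2)_r$, and $r\psi^2\to0$ as $r\to\infty$ by
(\ref{ineq-point}). Therefore
\begin{equation}\label{ineq-EU}
\int_0^\infty(U_t^2+U_r^2)\diff r\leq\En .
\end{equation}

Lemma~\ref{lem-m} in Appendix~A provides a smooth odd function $m$ such that, with
$\kappa=m'-1$,
\begin{equation}\label{eq-m}
\kappa(x)\,m(x)=\sin2x, \qquad |\kappa(x)|\leq1 \qquad\mbox{for all $x\in\RR$},
\end{equation}
and
\begin{equation}\label{ineq-m}
0\leq m(x)-x\leq\min\{x,\pi/2\}, \qquad |m(x)-2x|\leq Cx^2
\qquad\mbox{for $x\geq0$.}
\end{equation}
We define
\[ V=r\psi_r+m(\psi), \qquad Z=r\psi_t . \]
By (\ref{eq-wm}) and (\ref{eq-m}),
\[
V_r-Z_t=\kappa(\psi)\psi_r+\frac{\sin2\psi}{r}=\frac{\kappa(\psi)}{r}\,V,
\qquad
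V_t-Z_r=\kappa(\psi)\psi_t=\frac{\kappa(\psi)}{r}\,Z .
\]
This is the system (\ref{eq-dirac}). We also note that
\begin{equation}\label{eq-rel}
U_t=Z, \qquad U_r=V-\big(m(\psi)-\psi\big), \qquad
(r^2\psi)_r=rV+r\big(2\psi-m(\psi)\big).
\end{equation}
By (\ref{ineq-m}), both $m(\psi)-\psi$ and $2\psi-m(\psi)$ have the sign of $\psi$
or vanish. Hence, for each $t$ and almost every $r$,
\begin{equation}\label{ineq-signs}
\partial_r|U|\leq|V|, \qquad \partial_r|r^2\psi|\geq-r|V| .
\end{equation}

\subsubsection*{Step 2: Variance-Type Estimate}

In this step we work in the trapezoid
\[ D=\{(t,r): 0\leq r\leq1,\ |t|\leq2+r\}. \]
The solution is assumed to be small on the side $r=1$ only. It may be large near
the axis.

\begin{lemma}\label{lem-core}
Let $0<\delta\leq1/2$. Let $\psi$ be a solution of (\ref{eq-wm}) that is smooth on
$D$, including the axis $r=0$, and suppose that
\[ \int_{-3}^3(\psi^2+V^2+Z^2)(t,1)\diff t\leq\delta^2 . \]
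Then
\begin{equation}\label{ineq-core1}
\int_{|t|\leq2+r}\big(r^2V^2+r^2Z^2+r^4\psi^2\big)(t,r)\diff t\leq C\delta^2
\qquad\mbox{for $0<r\leq1$},
\end{equation}
and
\begin{equation}\label{ineq-core2}
\int_{-2}^2r^2|\psi(t,r)|\diff t\leq C\delta r+C\delta^2\log^3(1/\delta)
\qquad\mbox{for $\delta\leq r\leq1$}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-core}]
From (\ref{eq-dirac}) we obtain the local form of (\ref{eq-virial}),
\[
\partial_r\big(r^2(V^2+Z^2)\big)-2\,\partial_t\big(r^2VZ\big)
=2r\big[(1+\kappa)V^2+(1-\kappa)Z^2\big]\geq0 .
\]
Let $I(r)=r^2\int_{|t|\leq2+r}(V^2+Z^2)\diff t$. Integrating in $t$, we find
\[
I'(r)\geq r^2(V+Z)^2(2+r,r)+r^2(V-Z)^2(-2-r,r)\geq0 .
\]
Thus $I(r)\leq I(1)\leq\delta^2$, that is,
\begin{equation}\label{ineq-VZ}
\Big(\int_{|t|\leq2+r}(V^2+Z^2)(t,r)\diff t\Big)^{1/2}\leq\frac{\delta}{r}.
\end{equation}
The second inequality in (\ref{ineq-signs}) gives
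\[ r^2|\psi(t,r)|\leq|\psi(t,1)|+\int_r^1s|V(t,s)|\diff s . \]
By Minkowski's inequality and (\ref{ineq-VZ}), the right side has norm at most
$2\delta$ in $L^2(|t|\leq2+r)$. This proves (\ref{ineq-core1}).

For (\ref{ineq-core2}) we need the boundary condition on the axis. Let $|t|\leq2$.
We apply d'Alembert's formula to (\ref{eq-U}), with the roles of $t$ and $r$
interchanged:
\begin{align*}
0=U(t,0)={}&\frac{U(t-\delta,\delta)+U(t+\delta,\delta)}{2}
-\frac12\int_{t-\delta}^{t+\delta}U_r(\tau,\delta)\diff\tau\\
&+\frac12\int_0^\delta\int_{t-s}^{t+s}\frac{\sin2\psi(\tau,s)}{s}\diff\tau\diff s .
\end{align*}
The last term is at most $\delta$ in absolute value, because the force is bounded
by $1/s$. The first term differs from $U(t,\delta)$ by at most
$\frac12\int_{t-\delta}^{t+\delta}|U_t(\tau,\delta)|\diff\tau$. By (\ref{eq-rel})
and (\ref{ineq-m}), we have $|U_t|=|Z|$ and $|U_r|\leq|V|+\pi/2$. It follows that
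\[
|U(t,\delta)|\leq C\delta+\int_{t-\delta}^{t+\delta}(|V|+|Z|)(\tau,\delta)\diff\tau .
\]
Write $\|\cdot\|_p$ for the norm of $L^p(-2,2)$ in the variable $t$. Young's
inequality and (\ref{ineq-VZ}) yield $\|U(\cdot,\delta)\|_2\leq C\delta$. The first
inequality in (\ref{ineq-signs}) then gives, for $\delta\leq r\leq1$,
\[
\|U(\cdot,r)\|_2\leq C\delta+\int_\delta^r\frac{\delta}{s}\diff s
\leq C\delta\log(1/\delta).
\]
Finally, we integrate the last identity in (\ref{eq-rel}) from $\delta$ to $r$.
Since $s|2\psi-m(\psi)|\leq CU^2/s$ at radius $s$, we get
\[
\|r^2\psi(\cdot,r)\|_1\leq\delta\|U(\cdot,\delta)\|_1
+\int_\delta^r\Big(s\|V(\cdot,s)\|_1+\frac{C}{s}\|U(\cdot,s)\|_2^2\Big)\diff s .
\]
The three contributions are bounded by $C\delta^2$, $C\delta r$ and
$C\delta^2\log^3(1/\delta)$. This proves (\ref{ineq-core2}).
\end{proof}

\subsubsection*{Step 3: Radiation Estimate}

Let $0<\eta<1$ be a small parameter, and suppose that
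\begin{equation}\label{ineq-T}
0<T<T_+, \qquad \En\leq\eta^6T .
\end{equation}
We describe the incoming radiation at time $0$ and the outgoing radiation at time
$T$ by
\[
F(v)=LU(0,v)\quad(v>0), \qquad G(u)=\Lb U(T,T-u)\quad(u<T),
\]
and we extend both functions by zero. By (\ref{ineq-EU}), we have
$\int_\RR(F^2+G^2)\leq4\eta^6T$. By the Hardy--Littlewood theorem, the set on which
the centered maximal function of $F^2+G^2$ exceeds $40\eta^6$ has measure at most
$3T/10$. So we can choose $t_0\in[T/3,2T/3]$ such that
\begin{equation}\label{ineq-max}
\int_{t_0-\ell}^{t_0+\ell}(F^2+G^2)\leq80\,\eta^6\ell
\qquad\mbox{for all $\ell>0$}.
\end{equation}
For $\rho\geq0$, we introduce the regions
\[
\Gamma=\{(t,r): 0\leq t\leq T,\ r>0,\ |t-t_0|\leq5r\},
\qquad \Gamma_\rho=\Gamma\cap\{r\geq\rho\},
\]
and we put
\[ W=r\psi_r+2\psi . \]
The next lemma shows that $W$ is almost constant where $\psi$ is small. The
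estimate is uniform in $\rho$, although $\Gamma_\rho$ may contain arbitrarily many
dyadic scales.

\begin{lemma}\label{lem-rad}
Let $\eta$ be smaller than a universal constant, and assume (\ref{ineq-T}) and
(\ref{ineq-max}). Suppose that $|\psi|\leq\eta$ on $\Gamma_\rho$ for some
$\rho\geq0$. Then, on $\Gamma_\rho$,
\begin{align}
|LU-F(t+r)|&\leq C\eta, &
\big|L\big(W-\tfrac12F(t+r)\big)\big|&\leq\frac Cr\big(\eta^3+|F(t+r)|\big),
\label{ineq-in}\\
|\Lb U-G(t-r)|&\leq C\eta, &
\big|\Lb\big(W+\tfrac12G(t-r)\big)\big|&\leq\frac Cr\big(\eta^3+|G(t-r)|\big).
\label{ineq-out}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-rad}]
The reflection $t\mapsto T-t$ preserves the hypotheses and turns (\ref{ineq-in})
into (\ref{ineq-out}). So it suffices to prove (\ref{ineq-in}). As in Appendix~B,
we set
\[ v=t+r, \qquad P=LU, \qquad Q=P-F(v), \qquad X=LQ+\frac2rP . \]
By (\ref{eq-B1}) and (\ref{ineq-point}),
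\begin{equation}\label{ineq-Qfar}
|Q(t,r)|\leq\int_r^\infty\frac{2\sqrt{\En}}{s^{3/2}}\diff s=4\sqrt{\En/r}.
\end{equation}
Since $Q$ is also bounded on the part of $\Gamma$ near the axis, the number
$p=\sup_{\Gamma_\rho}|Q|$ is finite.

Let $(t,r)\in\Gamma_\rho$. The incoming ray from $(0,v)$ to $(t,r)$ lies in
$\Gamma_\rho$, and $v$ is constant along it. Moreover, $v\geq r$ and
$v\geq t_0-4r$, whence $v\geq t_0/5\geq T/15$. Thus $|\psi_0(v)|\leq4\eta^3$, by
(\ref{ineq-point}) and (\ref{ineq-T}). On the ray, the numerator in the integral in
(\ref{eq-B2}) is bounded by $C\eta^2(\eta+p+|F(v)|)$. Formula (\ref{eq-B2})
therefore gives
\begin{equation}\label{ineq-X}
r|X(t,r)|\leq C\big(\eta^3+\eta^2p+|F(v)|\big) \qquad\mbox{on $\Gamma_\rho$}.
\end{equation}

We claim that $p\leq C\eta$. If $r\geq T/100$, then $|Q|\leq40\eta^3$ by
(\ref{ineq-Qfar}). Suppose now that $(t,r)\in\Gamma_\rho$ and $r\leq T/100$. The
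outgoing segment $(t+s,r+s)$, $0\leq s\leq r$, lies in $\Gamma_\rho$. Along it, $v$
stays within distance $8r$ of $t_0$. Hence (\ref{ineq-max}) and the Cauchy--Schwarz
inequality show that
\begin{equation}\label{ineq-Favg}
\int_0^r|F(t+r+2s)|\diff s\leq C\eta^3r .
\end{equation}
We integrate (\ref{eq-B3}) along the segment and use (\ref{ineq-X}) and
(\ref{ineq-Favg}). The result is
\[
Q(t+s,r+s)=\frac{r^2}{(r+s)^2}\,Q(t,r)+O(\eta^3+\eta^2p), \qquad 0\leq s\leq r .
\]
Since $LU=Q+F(v)$, a second integration gives
\[
U(t+r,2r)-U(t,r)=\frac r2\,Q(t,r)+O\big(r(\eta^3+\eta^2p)\big).
\]
The left side is at most $3\eta r$ in absolute value. Altogether, we have
$p\leq C\eta+C\eta^2p$, and the claim follows for small $\eta$.

This is the first estimate in (\ref{ineq-in}). The second one follows from
(\ref{eq-B4}) and (\ref{ineq-X}), because $|2\psi-\sin2\psi|\leq C\eta^3$ on
$\Gamma_\rho$.
\end{proof}

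\subsubsection*{Step 4: Completing the Proof of Theorem \ref{th-blowup}}

We now combine the two lemmas and show that the smallness of $\psi$ extends down to
the axis.

\begin{proposition}\label{prop-small}
There is a universal constant $\eta_0\in(0,1)$ such that, for $0<\eta\leq\eta_0$,
conditions (\ref{ineq-T}) and (\ref{ineq-max}) imply $|\psi|<\eta$ on $\Gamma$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop-small}]
Suppose not. Then there are $\eta_n\to0$ and solutions $\psi_n$, with their own
$T$, $t_0$, $F_n$ and $G_n$, such that (\ref{ineq-T}) and (\ref{ineq-max}) hold but
$|\psi_n|\geq\eta_n$ somewhere in $\Gamma$. Let $\rho>0$ be the largest radius at
which this happens. By (\ref{ineq-point}), it exists and satisfies
$\rho\leq\eta_n^4T$. By continuity, $|\psi_n|\leq\eta_n$ on $\Gamma_\rho$, with
equality at some point of radius $\rho$. So Lemma~\ref{lem-rad} applies.

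Replace $\psi_n(t,r)$ by $\psi_n(t_0+4\rho t,4\rho r)$, and rescale $F_n$ and $G_n$
accordingly. The estimates (\ref{ineq-max}), (\ref{ineq-in}) and (\ref{ineq-out})
are invariant under this change, after which $t_0=0$ and $\rho=1/4$. For large $n$,
the rescaled solution is smooth on $D$, and
\begin{equation}\label{eq-apex}
|\psi_n(t_n,1/4)|=\eta_n \qquad\mbox{for some $|t_n|\leq5/4$}.
\end{equation}
Since $2+r\leq5r$ for $r\geq1/2$, the set $D\cap\{r\geq1/2\}$ lies in the rescaled
region $\Gamma_\rho$. Furthermore,
\begin{equation}\label{ineq-FG}
\|F_n\|_{L^2(-4,4)}+\|G_n\|_{L^2(-4,4)}\leq C\eta_n^3 .
\end{equation}

On the segment $r=1$, $|t|\leq3$, the functions $LU_n$ and $\Lb U_n$ have
$L^2$-norm $O(\eta_n)$, by (\ref{ineq-in}), (\ref{ineq-out}) and (\ref{ineq-FG}).
In view of (\ref{eq-rel}) and (\ref{ineq-m}), Lemma~\ref{lem-core} applies with
$\delta=C\eta_n$.

Put $\varphi_n=\psi_n/\eta_n$ and fix $\theta>0$. We have $\psi_t=Z/r$ and
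$|\psi_r|\leq(|V|+2|\psi|)/r$. So (\ref{ineq-core1}) bounds $\varphi_n$,
$\partial_t\varphi_n$ and $\partial_r\varphi_n$ in $L^2(|t|\leq2+r)$, uniformly in
$n$ and in $r\in[\theta,1]$. By the one-dimensional Sobolev inequality in $t$, the
functions $\varphi_n$ are uniformly bounded and uniformly H\"older continuous on
$D\cap\{r\geq\theta\}$. Along a subsequence, they converge locally uniformly on
$D\cap\{r>0\}$ to a function $\varphi$. In the interior $D^\circ$ of $D$, this
function is a distributional solution of
\begin{equation}\label{eq-lin}
\varphi_{tt}-\varphi_{rr}-\frac2r\,\varphi_r+\frac{2}{r^2}\,\varphi=0 .
\end{equation}

Let $W_\infty=r\varphi_r+2\varphi$. We divide the second estimates in
(\ref{ineq-in}) and (\ref{ineq-out}) by $\eta_n$ and pass to the limit, using
(\ref{ineq-FG}). This gives
\[ LW_\infty=\Lb W_\infty=0 \qquad\mbox{in $D^\circ\cap\{r>1/2\}$} \]
in the sense of distributions. By Lemma~\ref{lem-null}, we have $L\Lb W_\infty=0$
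in the convex set $D^\circ$. Hence $LW_\infty$ depends only on $t+r$, and
$\Lb W_\infty$ depends only on $t-r$. Every incoming or outgoing ray in $D^\circ$
meets $\{r>1/2\}$. Therefore $W_\infty$ equals a constant $2b$ in all of $D^\circ$.
Since $(r^2\varphi)_r=rW_\infty$, we conclude that
\[ r^2\varphi(t,r)=br^2+c(t) \qquad\mbox{for $|t|<2$ and $0<r<1$}, \]
with a continuous function $c$.

Next, we divide (\ref{ineq-core2}) by $\eta_n$ and let $n\to\infty$ with $r$ fixed.
We obtain
\[ \int_{-2}^2|br^2+c(t)|\diff t\leq Cr \qquad\mbox{for $0<r<1$}. \]
Letting $r\to0$ shows that $c\equiv0$. Thus $\varphi=b$ for $|t|<2$, and
(\ref{eq-lin}) forces $b=0$. This contradicts (\ref{eq-apex}), because $\varphi_n$
converges uniformly on $[-5/4,5/4]\times\{1/4\}$.
\end{proof}

Now let $k\neq0$, so that $\En>0$. Put $T=\eta_0^{-6}\En$ and suppose that $T<T_+$.
By Proposition~\ref{prop-small}, we have $|\psi(t_0,r)|<\eta_0$ for all $r>0$.
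Letting $r\to0$, we find $|k|\pi\leq\eta_0<1$, which is impossible. Hence
$T_+\leq C_*\En$ with $C_*=\eta_0^{-6}$. The last assertion of
Theorem~\ref{th-blowup} follows from (\ref{eq-alt}), since
$|w(t,r)|\leq\sup_{s\leq r}|\psi_r(t,s)|$. \qed

\subsection{Proof of Theorem \ref{th-scatter}}

Fix a sufficiently small universal constant $\eta\leq\eta_0$. Put
$T=\eta^{-6}\En+4R$ and $C_{**}=\eta^{-6}+4$, so that $T\leq T_1$. We may assume
that $T_+>T$. Choose $t_0$ as in Step~3, and note that $t_0>R$. By
Proposition~\ref{prop-small}, we have $|\psi|<\eta$ on $\Gamma$. In particular,
$k=0$. We set
\[
\sigma=t+r-t_0, \qquad \Sigma=\{0\leq t<T_+,\ r>0,\ \sigma\geq0\},
\]
and we split $\Sigma$ into
\[
\Sout=\Sigma\cap\{r\geq t-t_0\}, \qquad \Sin=\Sigma\cap\{r<t-t_0\}.
\]

We use the notation of Appendix~B and put $Y=|\psi|+|P|$. The incoming ray through
a point of $\Sigma$ lies in $\Sigma$ and starts at a radius $v\geq t_0>R$, where
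the data vanish. So $F(v)=0$ and $Q=P$ on $\Sigma$. By (\ref{ineq-point}),
(\ref{ineq-Qfar}) and (\ref{eq-B2}), we have on $\Sigma$
\begin{equation}\label{ineq-Y}
Y\leq5\sqrt{\En/r}, \qquad
|X(t,r)|\leq C\int_r^v\frac{Y(v-s,s)^3}{s^2}\diff s .
\end{equation}
The outgoing ray through a point of $\Sin$ starts on the axis and stays in $\Sin$.
Integrating (\ref{eq-B3}) and $LU=P$ along it, we get on $\Sin$
\begin{equation}\label{eq-axis}
P(t,r)=\frac1{r^2}\int_0^rs^2X(t-r+s,s)\diff s, \qquad
\psi(t,r)=\frac1r\int_0^rP(t-r+s,s)\diff s .
\end{equation}

{\em Smallness.} On $\Sout$ we have $Y\leq C\eta$. For $t\leq T$, this follows from
Lemma~\ref{lem-rad} with $\rho=0$. For $t\geq T$, it follows from (\ref{ineq-Y}),
because then $r\geq T/3$. For $t_0<\tau<T_+$, let $y(\tau)$ be the supremum of $Y$
over $\Sin\cap\{t\leq\tau\}$. The function $y$ is continuous. It tends to zero as
$\tau\searrow t_0$, since $\psi$ and $P$ vanish on the axis. By (\ref{ineq-Y}), we
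have $r|X|\leq C(y(\tau)+\eta)^3$ on $\Sigma\cap\{t\leq\tau\}$. Then
(\ref{eq-axis}) gives
\[ y(\tau)\leq C\big(y(\tau)+\eta\big)^3 . \]
As $\eta$ is small, continuity implies that $y(\tau)\leq\eta$ for all $\tau$. Thus
$Y\leq C\eta$ on all of $\Sigma$.

{\em Decay.} Fix $\tau<T_+$, and let $q$ be the supremum of $\sigma r^{-1/2}Y$ over
$\Sigma\cap\{t\leq\tau\}$. On $\Sout$ we have $\sigma\leq2r$, and hence
$\sigma r^{-1/2}Y\leq10\sqrt\En$ by (\ref{ineq-Y}). On the bounded set
$\Sin\cap\{t\leq\tau\}$, the quotient $Y/r$ is bounded, by smoothness. So $q$ is
finite. Since $\sigma$ is constant along incoming rays, (\ref{ineq-Y}) yields
\[
|X|\leq C\eta^2\,\frac{q}{\sigma}\int_r^\infty s^{-3/2}\diff s
\leq C\eta^2q\,\frac{r}{\sigma}\,r^{-3/2}
\qquad\mbox{on $\Sin\cap\{t\leq\tau\}$}.
\]
The ratio $r/\sigma$ increases along outgoing rays in $\Sin$. Therefore the first
formula in (\ref{eq-axis}) gives $|P|\leq C\eta^2q\,r^{1/2}/\sigma$, and the second
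gives the same bound for $|\psi|$. It follows that $q\leq10\sqrt\En+C\eta^2q$.
Hence $q\leq20\sqrt\En$ for every $\tau$, which means that
\begin{equation}\label{ineq-Ydecay}
\sigma Y\leq20\sqrt{\En r} \qquad\mbox{on $\Sigma$}.
\end{equation}
For $t\geq T$ we have $\sigma\geq(t+r)/3$. So (\ref{ineq-decay}) holds for
$T\leq t<T_+$.

{\em Global existence.} In the integral in (\ref{ineq-Y}), we use
(\ref{ineq-Ydecay}) for $s\leq\sigma$ and the bound $Y\leq5\sqrt{\En/s}$ for
$s\geq\sigma$. This gives
\[
|X|\leq C\En^{3/2}\Big(\sigma^{-3}\int_0^\sigma s^{-1/2}\diff s
+\int_\sigma^\infty s^{-7/2}\diff s\Big)\leq C\En^{3/2}\sigma^{-5/2}.
\]
If $t\geq T$ and $r\leq T/6$, then $\sigma\geq T/6$ on the ray that appears in
(\ref{eq-axis}). Hence $|\psi(t,r)|\leq C\En^{3/2}T^{-5/2}r$ there. So $w=\psi/r$
is bounded near the axis, and (\ref{eq-alt}) shows that $T_+=\infty$.

{\em Scattering.} For $t\geq T$, the bound (\ref{ineq-decay}) implies that
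\[
\|w^3h(|x|w)\|_{L^2(\RR^5)}^2\leq C\int_0^\infty\frac{\psi^6}{r^2}\diff r
\leq C\En^3\int_0^\infty\frac{r\diff r}{(t+r)^6}\leq C\En^3t^{-4}.
\]
Thus the right side of (\ref{eq-5d}) belongs to $L^1([T,\infty);L^2(\RR^5))$.
Duhamel's formula and the conservation of the free energy now give
(\ref{eq-scatter}). \qed

\begin{appendix}

\section{The Function $m$}

In the variable $\log r$, static solutions of (\ref{eq-wm}) are the trajectories of
a damped pendulum. The function $m$ describes the two trajectories that tend to
zero at infinity. Those solutions are singular at $r=0$.

\begin{lemma}\label{lem-m}
There is a smooth odd function $m:\RR\to\RR$ such that (\ref{eq-m}) and
(\ref{ineq-m}) hold with $\kappa=m'-1$.
\end{lemma}

\begin{proof}
The planar system $\dot x=y$, $\dot y=-y+\sin2x$ has a saddle point at the origin,
with eigenvalues $1$ and $-2$. Its local stable manifold is a smooth graph
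$y=-m(x)$ with $m'(0)=2$. By symmetry, $m$ is odd. The invariance of the graph
means that
\begin{equation}\label{eq-ode}
m(m'-1)=\sin2x .
\end{equation}
We extend $m$ by (\ref{eq-ode}) to the maximal interval $(0,x_*)$ on which it is
positive. Let $M(x)=\int_0^xm$. Integrating (\ref{eq-ode}), we get
$m^2=2M+2\sin^2x\geq2M$. Hence $(\sqrt{2M})'\geq1$ and $m\geq\sqrt{2M}\geq x$. In
particular, $|m'-1|\leq2$, and so $x_*=\infty$. We extend $m$ to $\RR$ as an odd
function.

For $x\geq\pi/2$ we have $|\kappa|\leq2/\pi$, and on $[0,\pi/2]$ we have
$\kappa\geq0$. To see that $\kappa\leq1$, put $g=m-\sin2x$. Then $g(0)=0$ and
\[ g'=2(1-\cos2x)-\frac gm \qquad\mbox{for $x>0$}. \]
So $g'>0$ wherever $g<0$, and this forces $g\geq0$ on $[0,\infty)$. We have proved
(\ref{eq-m}).

It follows that $0\leq m'\leq2$, and thus $m(x)\leq2x$ for $x\geq0$. Since $m$ is
nondecreasing, the integrals of $\kappa=\sin2x/m$ over the intervals
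$[j\pi/2,(j+1)\pi/2]$, $j\geq0$, alternate in sign and decrease in absolute value.
Therefore
\[ m(x)-x=\int_0^x\kappa\leq\int_0^{\pi/2}\kappa\leq\frac\pi2 . \]
Finally, $|m(x)-2x|\leq Cx^2$ holds near zero by Taylor's formula, and for all
other $x\geq0$ because $x\leq m(x)\leq2x$.
\end{proof}

\section{Commutator Identities}

Let $\psi$ be a smooth solution of (\ref{eq-ivp}). With $U=r\psi$ and $v=t+r$, we
define
\[
P=LU, \quad F(v)=P(0,v), \quad Q=P-F(v), \quad X=LQ+\frac2rP, \quad
W=r\psi_r+2\psi .
\]

\begin{lemma}\label{lem-null}
For $0\leq t<T_+$ and $r>0$, the following identities hold, where the integrands
are evaluated at the point $(v-s,s)$:
\begin{gather}
Q(t,r)=-\int_r^v\frac{\sin2\psi}{s}\diff s, \label{eq-B1}\\
X(t,r)=\frac{2F(v)-\sin2\psi_0(v)}{v}
+\int_r^v\frac{2\psi\cos2\psi-\sin2\psi+4P\sin^2\psi}{s^2}\diff s, \label{eq-B2}\\
L(r^2Q)=r^2X-2rF(v), \label{eq-B3}\\
L\big(W-\tfrac12F(v)\big)=\frac X2-\frac{2\psi-\sin2\psi}{2r}. \label{eq-B4}
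\end{gather}
Moreover, if $\varphi$ is a distributional solution of (\ref{eq-lin}), then
$L\Lb(r\varphi_r+2\varphi)=0$.
\end{lemma}

\begin{proof}
The operators $L$ and $\Lb$ commute, and we have $Lr=1$, $\Lb r=-1$, $Lv=2$ and
$\Lb v=0$. By (\ref{eq-U}),
\[ \Lb Q=\Lb P=-\frac{\sin2\psi}{r}. \]
Since $Q$ vanishes at $t=0$, this gives (\ref{eq-B1}). Using $rL\psi=P-\psi$, we
compute
\begin{align*}
\Lb X&=-L\Big(\frac{\sin2\psi}{r}\Big)-\frac{2\sin2\psi}{r^2}+\frac{2P}{r^2}\\
&=\frac{-\sin2\psi-2(P-\psi)\cos2\psi+2P}{r^2}
=\frac{2\psi\cos2\psi-\sin2\psi+4P\sin^2\psi}{r^2}.
\end{align*}
At $t=0$ we have $Q_r=0$, so that $LQ=\Lb Q=-\sin2\psi_0/r$. Integration along the
incoming ray now yields (\ref{eq-B2}). Identity (\ref{eq-B3}) is immediate from the
definitions. Since $W=U_r+\psi=\frac12(P-\Lb U)+\psi$, we have
\[ LW=\frac12LP+\frac{\sin2\psi}{2r}+\frac{P-\psi}{r}. \]
Together with $LP=LQ+2F'(v)$, this is (\ref{eq-B4}).

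For the last assertion, let $P=L(r\varphi)$. Equation (\ref{eq-lin}) reads
$\Lb P=-2\varphi/r$. The same computations give
$L(r\varphi_r+2\varphi)=\frac12(LP+2P/r)$ and
\[
\Lb\Big(LP+\frac2rP\Big)=\frac{-2\varphi-2(P-\varphi)+2P}{r^2}=0 . \qedhere
\]
\end{proof}

\end{appendix}

\frenchspacing

\end{document}
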